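\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newenvironment{parts}{\begin{list}{}{\setlength{\labelwidth}{1.5\parindent}%
\setlength{\labelsep}{.5\parindent}\setlength{\leftmargin}{2\parindent}}}{\end{list}}
\newcommand{\Part}[1]{\item[\upshape#1]}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{{\bar{\QQ}}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Supp}{\operatorname{Supp}}
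\newcommand{\e}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Span of the Exponents of a H\'enon Map]
{The Rational Span of the Lyapunov Exponents of Saddle Cycles
of Complex H\'enon Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37F80; Secondary: 37P30, 37P35, 37D25}
\keywords{H\'enon map, multiplier, Lyapunov exponent, Galois conjugates}

\begin{abstract}
Let $f$ be a polynomial automorphism of $\CC^2$ of positive entropy.
The exponent of a saddle point $p$ of period $n$ is
$\chi(p)=n^{-1}\log|\lambda(p)|$, where $\lambda(p)$ is the unstable
multiplier. We prove that these exponents always span a $\QQ$-vector
space of infinite dimension. It follows that neither the multipliers
nor their absolute values lie in a finitely generated field. When $f$
is defined over $\Qbar$, we show more precisely that a space of finite
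dimension contains the exponents of only finitely many cycles that
expand faster, by a fixed margin, than the measure of maximal entropy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f:\CC^2\to\CC^2$ be a \emph{H\'enon map}, by which we mean a
composition of one or more maps
\[
  (z,w)\longmapsto\bigl(w,P(w)-az\bigr),\qquad \deg P\ge2,\quad a\ne0.
\]
Every polynomial automorphism of $\CC^2$ of positive entropy is
conjugate to such a map~\cite{FM}. We write $d$ for the degree of $f$
and $\delta$ for its constant Jacobian determinant.

The \emph{exponent} of a periodic point $p$ of period $n$ is
\[
  \chi(p)=\frac1n\log|\lambda(p)|,
\]
where $\lambda(p)$ is an eigenvalue of $Df^n(p)$ of largest modulus.
When $p$ is a saddle, $\lambda(p)$ is its \emph{unstable multiplier}.

For a rational map of the Riemann sphere, Ji, Xie, and
Zhang~\cite{JXZ} proved that the finite exponents of cycles span an
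infinite-dimensional $\QQ$-vector space, unless the map is a power map,
a Chebyshev map, or a Latt\`es map. For H\'enon maps, Cantat and
Dujardin~\cite{CD} studied the weaker assertion that the multipliers do
not lie in a number field, and proved it under additional dynamical
hypotheses. Our main result is the full analogue of the theorem of Ji,
Xie, and Zhang. It has no exceptional cases.

\begin{theorem}
\label{theorem:main}
For every H\'enon map $f$, the $\QQ$-vector space spanned by
\[
  \bigl\{\chi(p):\text{$p$ is a saddle periodic point of $f$}\bigr\}
\]
has infinite dimension.
\end{theorem}

\begin{corollary}
\label{corollary:fields}
Let $f$ be a H\'enon map.
\begin{parts}
\Part{(a)}
No finitely generated subfield of $\CC$ contains $|\lambda(p)|^2$ for
every saddle $p$, and none contains $\lambda(p)$ for every saddle $p$.
\Part{(b)}
If $f$ is defined over $\Qbar$, then the exponents of its saddles span
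a $\Qbar$-vector space of infinite dimension.
\end{parts}
\end{corollary}

\begin{example}
The corresponding statement for the torus $(\CC^*)^2$ is false. Every
periodic point of $(z,w)\mapsto(z^2w,zw)$ is a saddle with exponent
$\log\frac{3+\sqrt5}{2}$.
\end{example}

Let $\mu$ be the measure of maximal entropy of $f$, and let
\begin{equation}
  \label{eqn:chif}
  \chi_f=\inf_{k\ge1}\frac1k\int\log\|Df^k\|\,d\mu
\end{equation}
be its positive Lyapunov exponent. We deduce
Theorem~\ref{theorem:main} from the following finiteness theorem.

\begin{theorem}
\label{theorem:finite}
Let $f$ be a H\'enon map, let $V\subset\RR$ be a finite-dimensional
$\QQ$-vector space, and let $\e>0$. Let $E$ be the set of saddles $p$
such that
\[
  \chi(p)\in V\quad\text{and}\quad\chi(p)\ge\chi_f+\e.
\]
\begin{parts}
\Part{(a)}
If $f$ is defined over $\Qbar$, then $E$ is finite.
\Part{(b)}
In general, every compact hyperbolic set of saddle type contains only
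finitely many points of $E$.
\end{parts}
\end{theorem}

To make use of it we need cycles above the threshold $\chi_f$.

\begin{proposition}
\label{proposition:large}
Every H\'enon map has a saddle $p$ with $\chi(p)>\chi_f$.
\end{proposition}

Theorem~\ref{theorem:finite} is proven in
Section~\ref{section:finite}. A linear relation among exponents is a
multiplicative relation among the algebraic numbers
$\lambda\bar\lambda$, so it is preserved by Galois conjugation. On the
other hand, periodic points have canonical height zero, so their
conjugates equidistribute with respect to $\mu$.

Proposition~\ref{proposition:large} is proven by contradiction in
Sections~\ref{section:cocycle}--\ref{section:large}. If it fails, the
expansion along unstable manifolds is constant in a measurable metric.
A computation near one saddle then shows that the stable direction is
holomorphic along its unstable manifold, or vice versa. Jensen's
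formula and a convexity argument force a slice of a Julia set to be a
straight line, which is known to be impossible.
Theorem~\ref{theorem:main} and Corollary~\ref{corollary:fields} are
proven in Section~\ref{section:main}, and
Section~\ref{section:questions} lists two questions that we leave open.

\section{Relation to earlier work}

\subsection{Rational maps in one variable}
Milnor conjectured that a rational map whose multipliers are integers
in an imaginary quadratic field is a power, Chebyshev, or Latt\`es map.
This was proven by Ji and Xie~\cite{JX}. Huguin~\cite{Hu} extended it
to multipliers in any number field by combining arithmetic
equidistribution with Zdunik's theorem~\cite{Zd1,Zd2}, which is the
one-variable form of Proposition~\ref{proposition:large}. The span of
the exponents is treated in~\cite{JXZ}. See~\cite{ML} for multiplier
lengths in finitely generated fields and for an analogue for regular
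polynomial skew products.

\subsection{Multipliers of H\'enon maps}
The closest earlier result is due to Cantat and Dujardin~\cite{CD}.
They show that the unstable multipliers of $f$ do not lie in a number
field if $f$ is hyperbolic and has two saddles with different
exponents, or if $f$ has a saddle with $\chi(p)>\chi_f$. They apply
this to maps with small Jacobian. Corollary~\ref{corollary:fields}(a)
removes these hypotheses, allows finitely generated fields, and uses
only the moduli of the multipliers. The related problem of recovering
$f$ from its multipliers is studied in~\cite{CD2}.

\subsection{Origin of the techniques}
The Galois averaging in Section~\ref{section:finite} adapts arguments
from~\cite{Hu,JXZ}. Equidistribution and specialization were applied to
multipliers of H\'enon maps in~\cite{CD}.
Section~\ref{section:cocycle} uses the classical arguments of
Liv\v{s}ic and Hopf. Section~\ref{section:passage} uses a Dulac normal
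form and Shilnikov's boundary value problem~\cite{Sh}. Extracting
regularity of an invariant bundle from a distortion cocycle is a
familiar idea in Anosov dynamics; compare~\cite{HK} and the templates
of Tsujii and Zhang~\cite{TZ}. The two convexity arguments in
Section~\ref{section:large} are relatives, respectively, of the formula
of Bedford and Smillie for $\chi_f$ in terms of critical
points~\cite{BS5} and of the zero-variance case in the work of Makarov
and Zdunik on harmonic measure~\cite{Ma,Zd1}.

\section{Currents and invariant manifolds}
\label{section:background}

Let $G^\pm=\lim d^{-k}\log^+\|f^{\pm k}\|$ be the Green functions of
$f$, and let $T^\pm=dd^cG^\pm$, so that $\mu=T^+\wedge T^-$. The
following facts are due to Bedford, Lyubich, and Smillie; see
\cite{BS1}, \cite{BS3}, and \cite[\S\S2, 4, 6, 8, 9]{BLS}. Each has a
counterpart for $f^{-1}$.

\begin{theorem}
\label{theorem:background}
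Let $f$ be a H\'enon map.
\begin{parts}
\Part{(a)}
The function $G^+$ is plurisubharmonic, is jointly continuous in the
point and the coefficients of $f$, and satisfies $G^+\circ f=dG^+$. On
$\{G^+>0\}$ it is pluriharmonic and has no critical points. The sets
$\{G^-=0,\ G^+\le t\}$ are compact. There are finitely many points of
each period, and there is no periodic algebraic curve.
\Part{(b)}
The measure $\mu$ is mixing, with exponents $\chi_f>0$ and
$-\chi_f'<0$, where $\chi'_f=\chi_f-\log|\delta|$. For $q$ in the
invariant full measure set $\Rcal$ of regular points, the Pesin
manifolds $W^u(q)$ and $W^s(q)$ are injectively immersed copies of $\CC$.
\Part{(c)}
Saddles exist, and their invariant manifolds are also copies of $\CC$.
A holomorphic disk on which $G^+$ is not harmonic has a transverse
intersection with the stable manifold of every saddle.
\Part{(d)}
There are a bidisk $B$, compact families $\Lcal^+$ and $\Lcal^-$ of
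disjoint graphs in $B$, and nonzero finite measures $\rho^\pm$ on
$\Lcal^\pm$ without atoms, such that on $B$ we have
\[
  L^\pm:=\int[\Delta]\,d\rho^\pm(\Delta)\le T^\pm.
\]
The disks of $\Lcal^+$ \textup(resp.\ $\Lcal^-$\textup) lie in stable
\textup(resp.\ unstable\textup) manifolds of points of $\Rcal$, and
every disk of $\Lcal^+$ meets every disk of $\Lcal^-$. The currents
$L^\pm$ have continuous potentials. A holomorphic disk $\Gamma$ is
transverse to all but countably many disks of $\Lcal^\pm$, and
$L^\pm\wedge[\Gamma]=\int[\Delta\cap\Gamma]\,d\rho^\pm(\Delta)$.
\Part{(e)}
If $L$ is a closed positive $(1,1)$-current on an open set and
$\theta\ge0$ is a test function on that set, then
\[
  d^{-k}f^k_*(\theta L)\longrightarrow
  \Bigl(\int\theta L\wedge T^+\Bigr)T^-.
\]
The exterior derivative and the $dd^c$ of the left side tend to $0$ in
mass. Hence the convergence persists after wedging with a closed
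positive current that has continuous potential.
\end{parts}
\end{theorem}

\begin{definition}
Let $p$ be a saddle. We fix a biholomorphism $\psi_p:\CC\to W^u(p)$
with $\psi_p(0)=p$, and we put $g_p=G^+\circ\psi_p$. The map $f$ is
\emph{unstably connected} if, for some saddle $p$, the set $\{g_p=0\}$
has no compact component.
\end{definition}

\begin{theorem}
\label{theorem:BS6}
\textup{(Bedford--Smillie \cite[\S\S0, 2, 3, 7]{BS6})}
Suppose that $f$ is unstably connected. Then $\chi_f=\log d$, and
$\Sigma=\Supp(T^-)\cap\{G^+>0\}$ is laminated by Riemann surfaces. Each
leaf is biholomorphic to the upper half-plane $\HH$ by a map that turns
$G^+$ into the imaginary part. If $q$ is a saddle or a regular point,
then $W^u(q)\cap\{G^+>0\}$ is a union of leaves. On $\{G^+>0\}$ the
current $T^-$ is given by a holonomy invariant transverse measure.
\end{theorem}

\begin{theorem}
\label{theorem:CD}
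\textup{(Cantat--Dujardin \cite[Proposition~2.2 and Theorem~2.7]{CD})}
Let $p$ be a saddle of a H\'enon map.
\begin{parts}
\Part{(a)}
If a nonempty relatively open subset of $\Supp(dd^cg_p)$ lies in a
$C^1$ curve, then $\lambda(p)$ is real.
\Part{(b)}
The set $\Supp(dd^cg_p)$ is not a line through the origin.
\end{parts}
\end{theorem}

We need to know that the iterates of the single box in
Theorem~\ref{theorem:background}(d) account for almost all of every
slice of $T^\pm$.

\begin{lemma}
\label{lemma:slices}
Discard any null sets from $\Lcal^\pm$. Let $\Gamma^\pm$ be embedded
holomorphic disks, and let $m^\pm=dd^c(G^\pm|_{\Gamma^\pm})$.
\begin{parts}
\Part{(a)}
For $m^+$-almost every $u\in\Gamma^+$ there is a disk
$S_u=f^{-j}(\Delta)$, with $\Delta\in\Lcal^+$, that crosses $\Gamma^+$
transversally at $u$. Likewise, for $m^-$-almost every $s\in\Gamma^-$
there is a disk $U_s=f^{j}(\Delta)$, with $\Delta\in\Lcal^-$, that
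crosses $\Gamma^-$ transversally at $s$.
\Part{(b)}
These disks can be chosen measurably and with the following property.
If $\Rcal'$ is invariant and $\mu(\Rcal')=1$, then for almost every pair
$(s,u)$ we have $f^k(U_s)\cap S_u\subset\Rcal'$ for all $k\ge0$.
\Part{(c)}
The current $T^-$ is carried by the union of the disks $f^j(\Delta)$
with $j\ge0$ and $\Delta\in\Lcal^-$.
\end{parts}
\end{lemma}

\begin{proof}
Choose a test function $0\le\theta\le1$ on $B$ with
$\kappa=\int\theta L^+\wedge T^->0$. The slice of
$d^{-j}(f^j)^*(\theta L^+)$ on $\Gamma^+$ has the form $h_jm^+$ with
$0\le h_j\le1$. Theorem~\ref{theorem:background}(e), applied to
$[\Gamma^+]$, shows that $h_jm^+\to\kappa m^+$. Since the $h_j$ are
bounded, $\int_Ah_j\,dm^+\to\kappa m^+(A)$ for every relatively compact
Borel set $A$. So for almost every $u$ there is a least $j$ with
$h_j(u)>0$. Let $\Delta(u)$ be the disk of $\Lcal^+$ through $f^j(u)$.
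By Theorem~\ref{theorem:background}(d), the preimage of a
$\rho^+$-null set under $u\mapsto\Delta(u)$ is $m^+$-null. The
countably many tangent disks form such a null set. The same argument
applies to $f^{-1}$, and this proves~(a).

For $k\ge0$ we have
\[
  \iint[f^k(\Delta^-)\cap\Delta^+]\,d\rho^-\,d\rho^+
  =f^k_*L^-\wedge L^+\le d^k\mu
\]
on $f^k(B)\cap B$. So for almost every pair $(\Delta^-,\Delta^+)$ all
of these intersections lie in $\Rcal'$, which gives~(b). For~(c), apply
the density argument above to the trace measures of
$d^{-j}f^j_*(\theta L^-)$, with $\int\theta L^-\wedge T^+>0$. These
currents are at most $T^-$ and converge to a positive multiple of $T^-$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:finite}}
\label{section:finite}

We view $\Qbar$ as a subfield of $\CC$. The arithmetic input is the
following case of the equidistribution of points of small height.

\begin{theorem}
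\label{theorem:equi}
\textup{(Yuan~\cite{Yu}, Lee~\cite{Lee}; see also~\cite{DF})}
Let $f$ be a H\'enon map defined over a number field $K\subset\CC$. Let
$(q_j)$ be a sequence of periodic points such that every algebraic
curve contains $q_j$ for only finitely many $j$. Then the uniform
probability measures on the sets $\Gal(\Qbar/K)q_j$ converge to $\mu$.
\end{theorem}

\begin{lemma}
\label{lemma:average}
Let $f$ be defined over $K$, and let $p_1,p_2,\ldots$ lie in distinct
cycles. Then, with respect to Haar measure,
\[
  \limsup_{j\to\infty}\int_{\Gal(\Qbar/K)}\chi(\sigma p_j)\,d\sigma
  \le\chi_f.
\]
\end{lemma}

\begin{proof}
Let $O_j$ be the cycle of $p_j$, and let $\mu_j$ be the average, over
$q\in O_j$, of the uniform measures on the Galois orbits of $q$. These
measures are supported in the compact set $\{G^+=G^-=0\}$. We claim
that $\mu_j\to\mu$.

Let $C$ be an irreducible curve and let $N\ge1$. The curves
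$C,f(C),\ldots,f^{N-1}(C)$ are distinct, so for large $j$ no point of
$O_j$ lies on two of them. They all contain the same number of points
of $O_j$, so $\#(O_j\cap C)\le\#O_j/N$. Thus the proportion of $O_j$
on any fixed curve tends to $0$.

If the claim fails, there are a continuous $\varphi$ and an $\eta>0$
with $\int\varphi\,d\mu_j>\int\varphi\,d\mu+2\eta$ for infinitely many
$j$. For these $j$, the Galois average of $\varphi$ exceeds
$\int\varphi\,d\mu+\eta$ at a proportion of the points of $O_j$ that is
bounded away from $0$. There are only countably many curves over
$\Qbar$, so from among these points we can select a sequence to which
Theorem~\ref{theorem:equi} applies. This is a contradiction.

The exponent of a cycle is at most the average of
$k^{-1}\log\|Df^k\|$ over the cycle. So the integral in the lemma is at
most $k^{-1}\int\log\|Df^k\|\,d\mu_j$. Let $j\to\infty$ and
use~\eqref{eqn:chif}.
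\end{proof}

\begin{proof}[Proof of Theorem $\ref{theorem:finite}$]
Put $w(p)=\lambda(p)\overline{\lambda(p)}$.

(a)\enspace
Choose $q_1,\ldots,q_r\in E$ whose exponents span the same space as the
exponents of all points of $E$. Then each $p\in E$ satisfies a relation
\begin{equation}
  \label{eqn:relation}
  w(p)^{e_0}=w(q_1)^{e_1}\cdots w(q_r)^{e_r},
  \qquad e_i\in\ZZ,\quad e_0\ge1.
\end{equation}
Let $K$ be a number field that is stable under complex conjugation and
contains the coefficients of $f$ and the numbers $w(q_i)$. For
$\sigma\in\Gal(\Qbar/K)$, define $\sigma'\in\Gal(\Qbar/K)$ by
$\sigma'(z)=\overline{\sigma(\bar z)}$.

By~\eqref{eqn:relation}, the quotient $\sigma w(p)/w(p)$ is a root of
unity. If $p$ has period $n$, then $\sigma\lambda(p)$ is an eigenvalue
of $Df^n(\sigma p)$. Therefore
\begin{align*}
  2n\chi(p)=\log|\sigma w(p)|
  &=\log|\sigma\lambda(p)|+\log|\sigma'\lambda(p)|\\
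  &\le n\chi(\sigma p)+n\chi(\sigma'p).
\end{align*}
The automorphism $\sigma\mapsto\sigma'$ preserves Haar measure, so
\[
  \chi_f+\e\le\chi(p)\le\int\chi(\sigma p)\,d\sigma
  \quad\text{for all $p\in E$.}
\]
Lemma~\ref{lemma:average} now shows that $E$ is finite.

(b)\enspace
Let $\Lambda$ be a compact hyperbolic set of saddle type, and suppose
that $E\cap\Lambda$ is infinite. Choose the points $q_i$ in
$E\cap\Lambda$ so that every $p\in E\cap\Lambda$ satisfies a
relation~\eqref{eqn:relation}. Let $t_0\in\RR^N$ list the real and
imaginary parts of the coefficients of the factors of $f$, and write
$f_t$ for the map with parameter $t$.

By structural stability~\cite[\S18.2]{KH}, there is a ball
$\Omega\ni t_0$, with rational center and radius, over which all
periodic points $p\in\Lambda$ continue as saddles $p(t)$ satisfying
$|\chi(p(t))-\chi(p)|<\e/3$. The measure $\mu$ depends continuously on
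$t$ because the Green functions do. So $\chi_{f_t}$ is upper
semicontinuous by~\eqref{eqn:chif}, and we may assume that
$\chi_{f_t}<\chi_f+\e/3$ on $\Omega$.

Let $Z$ be the smallest variety defined over $\QQ$ that contains $t_0$.
Then $t_0$ is a smooth point of $Z$, so it has a neighborhood
$Z_0\subset\Omega$ in $Z(\RR)$ that is a connected real analytic
manifold. The functions $w(p(t))$ are real analytic on $\Omega$. They
are also semialgebraic over $\QQ$, because the graph of $p(t)$ is a
connected component of $\{(t,q):t\in\Omega,\ f_t^n(q)=q\}$. Hence the
set of $t$ at which a given relation~\eqref{eqn:relation} persists is
described by sign conditions on finitely many polynomials over $\QQ$.
Each of these polynomials either vanishes on $Z$ or is nonzero at
$t_0$. So the relation holds near $t_0$ in $Z_0$, and by analytic
continuation it holds on all of $Z_0$.

The real algebraic numbers form a real closed field, so $Z_0$ contains
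a point $t_1$ with algebraic coordinates. The map $f_{t_1}$ has
infinitely many saddles $p(t_1)$ whose exponents lie in the span of the
$\chi(q_i(t_1))$ and exceed $\chi_{f_{t_1}}+\e/3$. This contradicts~(a).
\end{proof}

\section{The unstable cocycle}
\label{section:cocycle}

In this section we draw some first consequences from the hypothesis
\begin{equation}
  \label{eqn:H}
  \tag{$*$}
  \chi(p)\le\chi_f\quad\text{for every saddle $p$.}
\end{equation}
Since the Jacobian is constant, \eqref{eqn:H} holds for $f$ if and only
if it holds for $f^n$, where $n$ is any nonzero integer.

\begin{definition}
An \emph{unstable frame} is a measurable choice of a nonzero vector
$v(q)$ tangent to $W^u(q)$ at $q$, for almost every $q\in\Rcal$. It
determines a cocycle by
\[
  Df^n\,v(q)=c_n(q)\,v(f^nq),\qquad c=c_1.
\]
We let $v^*(q)$ be the vector tangent to $W^s(q)$ with
$\det(v,v^*)=1$. The cocycle of $v^*$ is $\delta/c$.
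\end{definition}

\begin{lemma}
\label{lemma:closing}
Fix an unstable frame and $\eta>0$. Every set of positive measure has a
subset $A$ of positive measure with the following property. If $q\in A$
and $f^nq\in A$ with $n\ge1$, then $f^n$ has a saddle fixed point whose
unstable eigenvalue $\lambda$ satisfies $|\lambda/c_n(q)-1|<\eta$.
\end{lemma}

\begin{proof}
Take $A$ of small diameter inside a compact subset of a Pesin block on
which $v$ and the Lyapunov frames are continuous. Write
$i^*=\min(i,n-i)$. Katok's closing lemma \cite{Ka}, \cite[\S15.1]{BP}
gives a saddle fixed point $p$ of $f^n$ with
\[
  \operatorname{dist}(f^ip,f^iq)\le\eta'e^{-\kappa i^*}
  \quad\text{for $0\le i\le n$.}
\]
Here $\kappa>0$ is fixed, and $\eta'\to0$ with the diameter of $A$.

In the Lyapunov frames along the orbit of $q$, the matrices $Df(f^iq)$
are diagonal and uniformly hyperbolic. The frames distort norms by at
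most $Ce^{\e i^*}$, where the block is chosen with $\e$ much smaller
than $\kappa$. So $Df^n(p)$ is a product of perturbations of these
diagonal matrices, and the sum of the errors tends to $0$ with the
diameter of $A$. We include the change of frame from $f^nq$ to $q$ in
the last error. Each factor preserves the cone of slopes at most $1$.
On that cone it multiplies the first coordinate by the expanding
diagonal entry times $1+O(\text{error})$. Apply this to the eigenvector
in the cone.
\end{proof}

\begin{definition}
Fix an integer $M\ge2+\chi_f/\chi'_f+\chi'_f/\chi_f$. A saddle fixed
point of $f^n$ with eigenvalues $|\lambda|>1>|\nu|$ has
\emph{independent phases} if
\[
  (\lambda/|\lambda|)^a\ne(\nu/|\nu|)^b
  \quad\text{for all integers $0\le a,b\le M$ with $a+b>0$.}
\]
In that case none of $\lambda$, $\nu$, $\nu/\lambda$ is real.
\end{definition}

\begin{lemma}
\label{lemma:cases}
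Assume~\eqref{eqn:H}. Then there is an unstable frame with
$|c|=e^{\chi_f}$ almost everywhere for which one of the following holds.
\begin{parts}
\Part{(I)}
Some iterate $f^n$ has a saddle fixed point with independent phases.
\Part{(II)}
For some $N\ge1$, the function $c^N$ is constant almost everywhere.
\end{parts}
\end{lemma}

\begin{proof}
Start with a frame of unit vectors. The function
$\varphi=\log|c|-\chi_f$ is bounded and has mean zero. Write
$\varphi_n$ for its Birkhoff sums. By~\eqref{eqn:H} and
Lemma~\ref{lemma:closing}, there is a set $A$ of positive measure such
that $\varphi_n(q)\le1$ whenever $q,f^nq\in A$. Almost every orbit
visits $A$ infinitely often, so
\[
  b(q)=\sup\{\varphi_n(q):n\ge0,\ f^nq\in A\}
\]
is finite almost everywhere, and $b-b\circ f\ge\varphi$. A coboundary
that is bounded below has integral zero, by the ergodic theorem and
recurrence. Hence $b-b\circ f=\varphi$, and replacing $v$ by $e^{-b}v$
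gives $|c|=e^{\chi_f}$.

Now consider the cocycle with values in the torus $S^1\times S^1$
formed by the phases of $c$ and $\delta/c$. By~\cite[\S3]{Zi}, it is
cohomologous to a cocycle with values in a closed subgroup $H$ whose
skew product with fiber $H$ is ergodic. Consider the characters
$(z,z')\mapsto z^az'^{-b}$ with $0\le a,b\le M$ and $a+b>0$.

If one of them is trivial on the identity component of $H$, then a
positive power of it is trivial on $H$. Since $a+b>0$, this says that
$(c/|c|)^N$ is cohomologous to a constant for some $N\ge1$. Multiplying
$v$ by a suitable measurable function of modulus one gives~(II).

Otherwise some $h\in H$ lies in none of their kernels. Apply
Lemma~\ref{lemma:closing} inside a set on which the transfer function
is nearly constant. By ergodicity of the skew product, there are
$q,f^nq\in A$ for which the phases of $c_n(q)$ and $\delta^n/c_n(q)$
are as close to $h$ as we wish. The resulting saddle has independent
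phases.
\end{proof}

We fix such a frame, and we define a homomorphism on $\CC^*$ by
\[
  \pi(t)=|t|\quad\text{in case (I)},\qquad
  \pi(t)=t^N\quad\text{in case (II)}.
\]
Thus $\pi(c)$ is constant. A vector field on a stable or unstable
manifold is called \emph{flat} if it is constant in a biholomorphic
parametrization by $\CC$. The map $f$ takes flat fields to flat fields.

\begin{lemma}
\label{lemma:hopf}
There is an invariant set $\Rcal'\subset\Rcal$ of full measure with the
following property. If $q,q'\in\Rcal'$ lie on one unstable manifold,
then the flat field that equals $v(q)$ at $q$ equals $t\,v(q')$ at
$q'$, with $\pi(t)=1$. The same is true for $v^*$ on stable manifolds.
\end{lemma}

\begin{proof}
Let $\psi_q:\CC\to W^u(q)$ be the parametrization with $\psi_q(0)=q$
and $\psi_q'(0)=v(q)$. By Lusin's theorem, $q\mapsto\psi_q$ is
continuous, for locally uniform convergence, on a compact set $Q$ with
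$\mu(Q)>1/2$. We require that the backward orbits of points of $\Rcal'$
visit $Q$ with frequency $\mu(Q)$, and that $|c|$ and $\pi(c)$ take
their constant values on $\Rcal'$.

Write $q'=\psi_q(z)$, $q_k=f^{-k}q$, and $q_k'=f^{-k}q'$. Then
$q_k'=\psi_{q_k}(z_k)$ with $|z_k|=e^{-k\chi_f}|z|$. Also
$\psi_{q_k}'(z_k)=t_kv(q'_k)$, where $\pi(t_k)=\pi(t)$ because $\pi(c)$
is constant. For infinitely many $k$, both $q_k$ and $q'_k$ lie in $Q$,
and along these $k$ we have $t_k\to1$. So $\pi(t)=1$. The proof for
$v^*$ uses forward orbits.
\end{proof}

\section{Orbits that pass near a saddle}
\label{section:passage}

This section is purely local. Let $F$ be a holomorphic germ with a
saddle fixed point whose eigenvalues satisfy $|\lambda|>1>|\nu|>0$.
Resonances are allowed. For $k\ge1$ we abbreviate
\[
  x=\lambda^{-k},\qquad y=\nu^k,
\]
and all limits are taken as $k\to\infty$. Put
$\vartheta=\max(|\lambda|^{-1},|\nu|)$, and fix an integer $\ell$ with
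$\vartheta^\ell<|\nu/\lambda|$. Then $(k\vartheta^k)^\ell=o(xy)$.

\begin{lemma}
\label{lemma:normalform}
There are holomorphic coordinates $(u,s)$ and an $r>0$ with the
following properties.
\begin{parts}
\Part{(a)}
We have $F(u,s)=\bigl(\lambda u(1+a),\nu s(1+b)\bigr)$, where the
functions $a$ and $b$ are divisible by $us$ and are polynomials modulo
$(us)^\ell$.
\Part{(b)}
For large $k$ there are holomorphic functions $X=xu(1+\e_k)$ and
$Y=ys(1+\e_k')$ on $\{|u|,|s|<r\}$ such that
\[
  F^k\bigl(X(u,s),s\bigr)=\bigl(u,Y(u,s)\bigr).
\]
The functions $\e_k$ and $\e'_k$ are $O(k\vartheta^k)$, and they differ
by $o(xy)$ from polynomials whose degree is bounded independently of
$k$. Both estimates are uniform.
\end{parts}
\end{lemma}

\begin{proof}
(a)\enspace
Take the invariant manifolds as axes and linearize $F$ on each of them.
Then $F=(\lambda ue^A,\nu se^B)$ with $A(u,0)=B(0,s)=0$. Replacing $u$
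by $ue^h$ changes $A$ to $A+h\circ F-h$, and similarly for $s$ and $B$.
With $h=\sum_{j\ge0}A(0,\nu^js)$ and the analogous choice for $B$, we
make $A$ and $B$ divisible by $us$.

Suppose that $A$ and $B$ are polynomials modulo $(us)^m$. Modulo
$(us)^{m+1}$, the remainder in $A$ has the form
$(us)^m(A_1(u)+A_2(s))$. If $h$ is divisible by $(us)^m$, the change of
coordinates adds $h(\lambda u,\nu s)-h(u,s)$ to $A$ and does not alter
$B$, again modulo $(us)^{m+1}$. All but finitely many of the numbers
$\lambda^{m+i}\nu^m-1$ and $\lambda^m\nu^{m+i}-1$, for $i\ge0$, have
modulus at least $1/2$. So a convergent $h$ removes all but finitely
many terms of the remainder. Treat $B$ in the same way and use
induction on $m$.

(b)\enspace
We look for an orbit of the form
$(u_i,s_i)=(\lambda^{i-k}u\xi_i,\nu^is\eta_i)$, $0\le i\le k$, with
$\xi_k=\eta_0=1$. The equations are
\[
  \xi_i=1-\sum_{i\le j<k}\xi_j\,a(u_j,s_j),\qquad
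  \eta_i=1+\sum_{0\le j<i}\eta_j\,b(u_j,s_j).
\]
If $|\xi_j|,|\eta_j|\le2$, then $u_js_j=O(\vartheta^k)$. So for small
$r$ the right sides are $1+O(k\vartheta^k)$, and they define a
contraction with constant $O(k\vartheta^k)$ in the sup norm. This gives
the solution. Replacing $a$ and $b$ by their polynomial parts moves the
solution by $O(k\vartheta^{\ell k})$. After this replacement, the
$\ell$th iterate of the contraction, started at $1$, is a polynomial in
$(u,s)$ of bounded degree, and it is within
$O((k\vartheta^k)^\ell)$ of the solution.
\end{proof}

\begin{definition}
A \emph{horizontal germ} $U$ is a graph $s=\sigma(u)$ near $u=0$,
together with a vector field
$e^{\alpha(u)}(\partial_u+\sigma'(u)\partial_s)$ along it. A
\emph{vertical germ} $S$ is a graph $u=\tau(s)$ near $s=0$, together
with a covector field $e^{\beta(s)}(du-\tau'(s)\,ds)$ along it. All
four functions are holomorphic, and subscripts denote their Taylor
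coefficients at $0$. We require $\alpha_0=\beta_0=0$ and
$|\sigma_0|,|\tau_0|<r/2$.
\end{definition}

\begin{lemma}
\label{lemma:expansion}
There is an integer $D$ with the following property. Let $U$ and $S$ be
a horizontal and a vertical germ. For large $k$, the map $F^k$ sends a
point of $U$ to a point of $S$ at which the covector of $S$, applied to
the image of the vector of $U$, equals $\lambda^ke^{\Theta_k}$, where
$\Theta_k\to0$ and
\begin{align}
  \Theta_k&=P_k(\tau_0)+y\bigl(\sigma_0\beta_1+o(1)\bigr),
    \label{eqn:E1}\\
  \Theta_k&=Q_k(\sigma_0)+x\bigl(\alpha_1\tau_0+o(1)\bigr),
    \label{eqn:E2}\\
  \Theta_k&=\tilde P_k(\tau_0)+Q_k(\sigma_0)
    +xy\bigl(\sigma_0\alpha_1\tau_1+\sigma_1\tau_0\beta_1
       -\sigma_1\tau_1+o(1)\bigr).
    \label{eqn:E3}
\end{align}
Here $P_k,\tilde P_k,Q_k$ are polynomials of degree at most $D$. The
first two depend only on $k$ and $U$, and the third depends only on $k$
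and $S$.
\end{lemma}

\begin{proof}
The point is $(X,s)$, where $(u,s)$ solves $u=\tau(Y)$ and
$s=\sigma(X)$. For large $k$ this is a contracting system with a
solution near $(\tau_0,\sigma_0)$. Write $\sigma'=\sigma'(X)$ and
$\tau'=\tau'(Y)$. Differentiating the identity in
Lemma~\ref{lemma:normalform}(b), we see that $DF^k$ takes $(1,\sigma')$
to $(\dot u,\,Y_u\dot u+Y_s\sigma')$, where
$\dot u=(1-X_s\sigma')/X_u$. Therefore
\begin{multline*}
  \Theta_k=\alpha(X)+\beta(Y)-\log(X_u/x)\\
  +\log\bigl((1-X_s\sigma')(1-Y_u\tau')-X_uY_s\sigma'\tau'\bigr).
\end{multline*}

We introduce two auxiliary variables $\xi$ and $\eta$. Let $(u,s)$ solve
\[
  u=\tau_0+\eta\,\frac{\tau(Y)-\tau_0}{y},\qquad
  s=\sigma_0+\xi\,\frac{\sigma(X)-\sigma_0}{x},
\]
and at this point put
\begin{multline*}
  \Phi_k(\xi,\eta)=\xi\frac{\alpha(X)}{x}+\eta\frac{\beta(Y)}{y}
   -\log\frac{X_u}{x}\\
  +\log\left(\Bigl(1-\xi\frac{X_s\sigma'}{x}\Bigr)
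     \Bigl(1-\eta\frac{Y_u\tau'}{y}\Bigr)
     -\xi\eta\frac{X_uY_s\sigma'\tau'}{xy}\right).
\end{multline*}
Then $\Theta_k=\Phi_k(x,y)$. We have $X/x\to u$ and $Y/y\to s$, together
with their derivatives. So on a small bidisk that does not depend on
$k$, the functions $\Phi_k$ are holomorphic and converge uniformly to
\[
  \xi\alpha_1u+\eta\beta_1s+\log(1-\xi\eta\sigma_1\tau_1),
\]
where now $u=\tau_0+\eta\tau_1s$ and $s=\sigma_0+\xi\sigma_1u$. Up to
terms of order three, this limit is
\[
  \xi\,\alpha_1\tau_0+\eta\,\sigma_0\beta_1
  +\xi\eta\,(\sigma_0\alpha_1\tau_1+\sigma_1\tau_0\beta_1-\sigma_1\tau_1).
\]
By Cauchy's estimates, \eqref{eqn:E1}--\eqref{eqn:E3} therefore hold
with $P_k$, $Q_k$, and $\tilde P_k$ replaced by
\[
  \Phi_k(x,0),\qquad\Phi_k(0,y),\qquad\Phi_k(x,0)-\Phi_k(0,0).
\]

It remains to approximate these quantities by polynomials. We have
\[
  \Phi_k(x,0)=\alpha(X)-\log(X_u/x)+\log(1-X_s\sigma'),
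\]
evaluated at $u=\tau_0$ and $s=\sigma(X(\tau_0,s))$. This depends only
on $k$, $U$, and $\tau_0$. Each of the following operations changes it
by $o(xy)$: replacing $\e_k$ by its polynomial approximation, replacing
$\sigma$, $\sigma'$, $\alpha$, and the logarithms by Taylor polynomials
of degree $\ell$, and computing $s$ by $\ell$ iterations from
$\sigma_0$. The result is a polynomial in $\tau_0$ whose degree is
bounded independently of $k$ and $U$. The terms $\Phi_k(0,0)$ and
$\Phi_k(0,y)$ are handled in the same way.
\end{proof}

\section{Proof of Proposition~\ref{proposition:large}}
\label{section:large}

Given a saddle fixed point $p$ of $F=f^n$, we use the coordinates of
Lemma~\ref{lemma:normalform}. We apply Lemma~\ref{lemma:slices} to the
disks $\Gamma^+\subset\{s=0\}$ and $\Gamma^-\subset\{u=0\}$ of radius
$r/2$. We normalize $\psi_p$ so that $\psi_p(u)=(u,0)$ near $0$. Thus
$m^+=dd^cg_p$ on $\Gamma^+$. The measures $m^\pm$ are nonzero and have
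no atoms.

A flat field makes $U_s$ into a horizontal germ with $\sigma_0=s$. If
$\zeta$ is a flat field on $S_u$, then a multiple of
$\det(\,\cdot\,,\zeta)$ makes $S_u$ into a vertical germ with
$\tau_0=u$. In this way we obtain measurable functions
$\sigma_1(s),\alpha_1(s)$ on $\Gamma^-$ and $\tau_1(u),\beta_1(u)$ on
$\Gamma^+$. The function $\tau_1$ is the slope of the stable direction
along $W^u(p)$.

\begin{lemma}
\label{lemma:slope}
Assume~\eqref{eqn:H}. Then $p$ and $n$ can be chosen so that either
$\tau_1$ or $\sigma_1$ is almost everywhere equal to a holomorphic
polynomial.
\end{lemma}

\begin{proof}
In case~(I) of Lemma~\ref{lemma:cases}, take $p$ with independent
phases. In case~(II), take any saddle.

By Lemma~\ref{lemma:slices}(b), for almost every $(s,u)$ the points
that Lemma~\ref{lemma:expansion} produces from $U_s$ and $S_u$ lie in
the set $\Rcal'$ of Lemma~\ref{lemma:hopf}. At these points, up to
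constants independent of $k$ and factors in the kernel of $\pi$, the
flat fields on $U_s$ and $S_u$ are $v$ and $v^*$. Since
$\det(v,v^*)=1$, we obtain
\[
  \pi(\lambda^ke^{\Theta_k})=C\,\pi(c)^{nk}
\]
with $C$ independent of $k$. But $\Theta_k\to0$, so
$\pi(\lambda)=\pi(c)^n$ and $C=1$. Thus $|\lambda|=e^{n\chi_f}$ and
$|\nu|=e^{-n\chi'_f}$, and for almost every $(s,u)$ and all large $k$,
\begin{equation}
  \label{eqn:vanish}
  \Re\Theta_k=0\quad\text{in case (I)},\qquad
  \Theta_k=0\quad\text{in case (II)}.
\end{equation}

In case~(II), let $\Pcal$ be the space of holomorphic polynomials of
degree at most $D+1$. In case~(I), let $\Pcal$ be the sum of that space
and its complex conjugate. Suppose that a measurable function $\phi$ on
$\Gamma^+$ is not almost everywhere equal to an element of $\Pcal$.
Then for a set of tuples $(u_j)$ of positive measure there are weights
$w_j$ with
\begin{equation}
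  \label{eqn:weights}
  \sum w_jP(u_j)=0\quad\text{for all $P\in\Pcal$},\qquad
  \sum w_j\phi(u_j)\ne0.
\end{equation}
Indeed, functions that are linearly independent modulo null sets have a
nonzero evaluation determinant on a set of tuples of positive measure.
In case~(I) the space $\Pcal$ is stable under conjugation, so by passing
to real or imaginary parts we take the weights to be real. The same
remarks apply on $\Gamma^-$.

\emph{Step 1: the functions $\beta_1$ and $\alpha_1$ lie in $\Pcal$.}
If $\beta_1$ does not, choose a tuple as in~\eqref{eqn:weights} and a
point $s\ne0$ such that~\eqref{eqn:vanish} holds for every pair
$(s,u_j)$. This is possible by Fubini's theorem. By~\eqref{eqn:E1},
\[
  \sum w_j\Theta_k(s,u_j)=\nu^k\bigl(\kappa+o(1)\bigr)
  \quad\text{with $\kappa\ne0$.}
\]
This contradicts~\eqref{eqn:vanish}, where in case~(I) we use that $\nu$
is not real. For $\alpha_1$, use~\eqref{eqn:E2} and $\lambda$.

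\emph{Step 2: if one of $\beta_1,\tau_1,\alpha_1,\sigma_1$ lies in
$\Pcal$, then it is a holomorphic polynomial.}
Only case~(I) needs proof. The map $F$ carries the germ of $S_u$ to the
germ of $S_{\lambda u}$, and it preserves the covector fields up to
constants. Using Lemma~\ref{lemma:normalform}(a) to first order in $s$,
we find that
\[
  \beta_1(\lambda u)-\nu^{-1}\beta_1(u)
  \quad\text{and}\quad
  \tau_1(\lambda u)-\lambda\nu^{-1}\tau_1(u)
\]
agree almost everywhere near $0$ with holomorphic functions. Let
$\kappa=\nu^{-1}$ or $\kappa=\lambda\nu^{-1}$ accordingly, and write
the function in question as $P+\overline{Q}$ with $Q(0)=0$. Then
$\overline{Q(\lambda u)}-\kappa\overline{Q(u)}$ agrees with a
holomorphic function on $\Supp(m^+)$ near $0$.

Near $0$ this support is uncountable, and $\lambda$ is not real. So by
Theorem~\ref{theorem:CD}(a) the support lies in no proper real analytic
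subset of a disk about $0$. Hence
$\overline{Q(\lambda u)}=\kappa\overline{Q(u)}$ identically, and every
monomial $u^j$ of $Q$ satisfies $\bar\lambda^j=\kappa$. Comparing moduli
and phases gives, respectively,
\begin{align*}
  j&=\chi_f'/\chi_f, & (\lambda/|\lambda|)^{j}&=\nu/|\nu|,\quad\text{or}\\
  j&=1+\chi'_f/\chi_f, & (\lambda/|\lambda|)^{j+1}&=\nu/|\nu|.
\end{align*}
Both contradict the independence of the phases, so $Q=0$. For
$\alpha_1$ and $\sigma_1$ the argument is the same, starting from the
holomorphic functions
$\alpha_1(\nu s)-\lambda^{-1}\alpha_1(s)$ and
$\sigma_1(\nu s)-\nu\lambda^{-1}\sigma_1(s)$.

\emph{Step 3: one of $\sigma_1,\tau_1$ lies in $\Pcal$.}
Suppose not. Choose tuples and weights $(s_i,w_i')$ for $\sigma_1$ and
$(u_j,w_j)$ for $\tau_1$, such that~\eqref{eqn:vanish} holds for all
pairs $(s_i,u_j)$. By Steps~1 and~2, the functions $s\alpha_1(s)$ and
$u\beta_1(u)$ are holomorphic polynomials. They lie in $\Pcal$, since
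Step~1 works equally well with degree $D$ in place of $D+1$. So the
weights annihilate every main term of~\eqref{eqn:E3} except the last,
and
\[
  \sum_{i,j}w_i'w_j\Theta_k(s_i,u_j)
  =(\nu/\lambda)^k\bigl(\kappa+o(1)\bigr)
  \quad\text{with $\kappa\ne0$.}
\]
This contradicts~\eqref{eqn:vanish}, because $\nu/\lambda$ is not real
in case~(I). Step~2 now finishes the proof.
\end{proof}

\begin{lemma}
\label{lemma:connected}
If $\tau_1$ is almost everywhere equal to a holomorphic function on
$\Gamma^+$, then $f$ is unstably connected.
\end{lemma}

\begin{proof}
We replace $f$ by $f^n$ and write $g=g_p$. The hypothesis gives a
holomorphic vector field $\zeta=\tau_1\partial_u+\partial_s$ along
$\Gamma^+$ that is nowhere tangent to $\Gamma^+$ and that is tangent to
a Pesin stable manifold at $m^+$-almost every point.

Suppose that $\{g=0\}$ has a compact component. Then a Jordan curve in
$\{g>0\}$ surrounds a zero of $g$. Since $g(\lambda u)=d\,g(u)$, we may
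take the curve inside $\Gamma^+$. Let $t>0$ be a regular value of $g$
that is smaller than its minimum on the curve, and let $\Omega$ be the
component of $\{g<t\}$ containing that zero. By the maximum principle,
$\Omega$ is a smooth Jordan domain, and every component of
$\Omega^*=\Omega\cap\{g>0\}$ reaches $\partial\Omega$. So $\Omega^*$ is
connected. The function $g$ is not harmonic on $\Omega$, so
$m^+(\Omega)>0$.

We claim that $g$ has a critical point in $\Omega^*$. If not, the sets
$\Omega\cap\{g\le t'\}$ are connected for $0<t'<t$, and so is their
intersection $Z=\Omega\cap\{g=0\}$. By
Theorem~\ref{theorem:background}(c), $\Omega$ contains a transverse
intersection with $W^s(p)$. The inclination lemma gives Jordan domains
$\Omega_k\subset\Omega$, with diameters tending to $0$, whose images
under $f^k$ are graphs converging to $\Omega$. For large $k$, the
function $g$ is positive on $\partial\Omega_k$ and is not harmonic on
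$\Omega_k$. So $Z$ has nonempty open and closed subsets of arbitrarily
small diameter. It is not a single point, since $m^+$ has no atoms.
Hence $Z$ is disconnected, and the claim follows.

Consider the holomorphic function
\[
  h=\partial G^+(\zeta)\quad\text{on $\Omega^*$.}
\]
At a critical point of $g$, the nonzero form $\partial G^+$ vanishes on
the tangent to $\Gamma^+$, so it does not vanish on $\zeta$. Thus $h$ is
not identically zero.

For $0<t'\le t$, put
\[
  I(\phi,t')=\int_{\bar\Omega\cap\{g=t'\}}\phi\,d^cg.
\]
These are integrals against positive measures of mass $m^+(\Omega)$.
Since $g$ is harmonic on $\Omega^*$, Green's formula shows that
$I(\phi,\,\cdot\,)$ is convex on $(0,t)$ when $\phi$ is subharmonic on
$\Omega^*$. In particular,
\begin{equation}
  \label{eqn:below}
  I(\log|h|,t')\quad\text{is bounded below as $t'\to0$.}
\end{equation}
If $\phi$ is smooth and subharmonic near $\bar\Omega$, then Jensen's
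formula
\[
  I(\phi,t')=\int_\Omega\phi\,dm^+
   +\int_0^{t'}\Bigl(\int_{\Omega\cap\{g<a\}}dd^c\phi\Bigr)da
\]
shows that $I(\phi,\,\cdot\,)$ extends to a convex function on $[0,t]$.

We apply this to $\phi_k=\log\|Df^k\zeta\|$. On $\bar\Omega$ we have
$\phi_k\le Cd^k$. On $\Supp(m^+)\cap\Omega$ the functions $\phi_k/k$
are uniformly bounded, and their limit superior is negative almost
everywhere. So $\int_\Omega\phi_k\,dm^+\le0$ for large $k$, by Fatou's
lemma. Convexity then gives
\[
  I(\phi_k,td^{-k})\le(1-d^{-k})\int_\Omega\phi_k\,dm^+
   +d^{-k}I(\phi_k,t)\le C'.
\]
The map $f^k$ sends $\{g=td^{-k}\}$ into the compact set
$\{G^-=0,\ G^+=t\}$, on which $\partial G^+$ is bounded. Also
$h=d^{-k}\partial G^+(Df^k\zeta)$. Therefore
\[
  I(\log|h|,td^{-k})\le C''-m^+(\Omega)\,k\log d,
\]
which contradicts~\eqref{eqn:below}.
\end{proof}

\begin{lemma}
\label{lemma:halfplane}
An unstably connected H\'enon map does not satisfy~\eqref{eqn:H}.
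\end{lemma}

\begin{proof}
Suppose that it does. Passing to an iterate, we assume that $f$ has a
saddle fixed point $p$. By Theorem~\ref{theorem:BS6} we have
$\chi_f=\log d$. Lemmas~\ref{lemma:cases} and~\ref{lemma:hopf} give each
manifold $W^u(q)$ with $q\in\Rcal'$ a well-defined Euclidean metric, in
which $v(q)$ has length one. The map $f$ multiplies lengths by $d$.

Let $\Sigma_1=\Sigma\cap\{G^+=1\}$. For $q\in\Sigma_1$, let $\gamma_q$
be the parametrization of the leaf through $q$ by $\HH$ such that
$G^+\circ\gamma_q=\Im$ and $\gamma_q(i)=q$. The product of the
transverse measure of $T^-$ with horizontal length in $\HH$ is a finite
measure $m$ on $\Sigma_1$. It is invariant under the flow
$q\mapsto\gamma_q(t+i)$. It is also invariant under the bijection
\[
  \Psi(q)=f\bigl(\gamma_q(i/d)\bigr),
\]
because $f$ multiplies horizontal length by $d$ and divides the
transverse measure by $d$.

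Almost every disk of $\Lcal^-$ meets $\Rcal'$, since
$L^+\wedge L^-\le\mu$. So by Lemma~\ref{lemma:slices}(c), for
$m$-almost every $q$ the leaf through $q$ lies in one of our Euclidean
planes. In an isometric holomorphic coordinate on that plane,
$\gamma_q$ becomes a univalent function $h_q:\HH\to\CC$. Put
\[
  A(q,r)=\log|h_q'(ir)|\quad\text{for $r>0$.}
\]
From $\gamma_{\Psi q}(z)=f(\gamma_q(z/d))$ we get
$A(\Psi q,r)=A(q,r/d)$. By Koebe's distortion theorem, the first and
second derivatives of the harmonic function $\log|h_q'(t+ir)|$ are
bounded, uniformly in $q$ and $t$, when $r$ stays in a compact set.

Let $\varphi(a)=\sqrt{1+a^2}$, and define
\[
  I(r)=\int\bigl(\varphi(A(q,r))-\varphi(A(q,1))\bigr)\,dm(q).
\]
The integrand is bounded, since $|\varphi'|\le1$. When $r$ is an
integer power of $d$, the integrand is a coboundary for $\Psi$, so
$I(r)=0$. We may differentiate twice under the integral sign. By flow
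invariance, the second derivative of $\varphi(\log|h'_q(t+ir)|)$ with
respect to $t$ has integral zero. Adding it to the second derivative
with respect to $r$ gives a Laplacian, so
\[
  I''(r)=\int\varphi''\bigl(A(q,r)\bigr)
    \left|\frac{h_q''(ir)}{h_q'(ir)}\right|^2dm(q)\ge0.
\]
A convex function that vanishes at every power of $d$ is zero. Hence
$h_q$ is affine for almost every $q$. In other words, on almost every
leaf, $G^+$ is a real affine function of the Euclidean coordinate.

Since $L^-\le T^-$, it follows that for almost every
$\Delta\in\Lcal^-$ the function $G^+$ is locally affine on all of
$\Delta\cap\{G^+>0\}$. By Lemma~\ref{lemma:slices}(a), some disk $U_s$
has the same property. Let $\psi$ be an affine parametrization of its
germ with $\psi(0)=(0,s)$, normalized so that the first coordinate of
$\psi'(0)$ is $1$. Lemma~\ref{lemma:normalform}(b) shows that
$f^k\psi(\lambda^{-k}u)\to(u,0)$ uniformly near $u=0$. So near $0$ the
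function $g_p$ is a uniform limit of the functions
$d^kG^+\psi(\lambda^{-k}u)$, and hence it is locally affine where it is
positive. By scaling, this holds on all of $\CC$.

On a component of $\{g_p>0\}$, the function $g_p$ is thus affine and
vanishes on the boundary, so the component is a half-plane. Therefore
$\Supp(dd^cg_p)$ consists of one line or of two parallel lines. It is
invariant under multiplication by $\lambda$, so it is a single line
through the origin. This contradicts Theorem~\ref{theorem:CD}(b).
\end{proof}

\begin{proof}[Proof of Proposition $\ref{proposition:large}$]
If the proposition fails for $f$, then $f$ and $f^{-1}$ both
satisfy~\eqref{eqn:H}. By Lemma~\ref{lemma:slope}, one of $\tau_1$ and
$\sigma_1$ is holomorphic. Lemma~\ref{lemma:connected}, applied to $f$
or to $f^{-1}$, shows that one of these maps is unstably connected.
This contradicts Lemma~\ref{lemma:halfplane}.
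\end{proof}

\section{Proof of Theorem~\ref{theorem:main} and its corollary}
\label{section:main}

\begin{proof}[Proof of Theorem $\ref{theorem:main}$]
By Proposition~\ref{proposition:large}, there are a saddle $q$ and an
$\e>0$ with $\chi(q)>\chi_f+\e$. The measure $dd^cg_q$ is nonzero and
has no atoms, so Theorem~\ref{theorem:background}(c) gives a transverse
homoclinic point of $q$. By the Birkhoff--Smale
theorem~\cite[\S6.5]{KH}, its orbit lies in a compact hyperbolic set
$\Lambda$ containing cycles that follow the homoclinic orbit once and
spend an arbitrarily long time near the cycle of $q$. The unstable
bundle is continuous on $\Lambda$, so the exponents of these cycles
tend to $\chi(q)$. Thus infinitely many cycles in $\Lambda$ have
exponent at least $\chi_f+\e$. By Theorem~\ref{theorem:finite}(b), no
finite-dimensional $\QQ$-vector space contains all of their exponents.
\end{proof}

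\begin{proof}[Proof of Corollary $\ref{corollary:fields}$]
(a)\enspace
Let $R\subset\CC$ be a finitely generated ring that is stable under
complex conjugation and contains the coefficients of the factors
$(w,P_i(w)-a_iz)$ of $f$. We choose $R$ so that the $a_i$ and the
leading coefficients of the $P_i$ are units. A cycle of $f$ corresponds
to a periodic sequence $(z_j)$ satisfying
\[
  P_j(z_j)=z_{j+1}+a_jz_{j-1},
\]
where the factors are indexed cyclically. Since $\deg P_j\ge2$,
induction on the total degree shows that the $R$-algebra generated by
the $z_j$ is spanned by the monomials having degree less than
$\deg P_j$ in each $z_j$. So periodic points and their multipliers are
integral over $R$. The product of the two multipliers is the unit
$\delta^n$. Hence $|\lambda(p)|^2$ and its inverse are integral over $R$.

Suppose that all of the numbers $|\lambda(p)|^2$ lie in a finitely
generated field $K$, which we may take to contain $R$. The integral
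closure of $R$ in $K$ is a finitely generated ring, and so its group of
units is finitely generated~\cite[Chapter~2]{La}. The exponents then
span a space of finite dimension, contrary to
Theorem~\ref{theorem:main}. Finally, if the multipliers lie in a
finitely generated field, then their squared moduli lie in the
compositum of that field and its complex conjugate.

(b)\enspace
Each exponent is the logarithm of a positive algebraic number. By
Baker's theorem~\cite[Theorem~2.1]{Ba}, logarithms of algebraic numbers
that are linearly independent over $\QQ$ remain so over $\Qbar$.
\end{proof}

\section{Further questions}
\label{section:questions}

Theorem~\ref{theorem:finite} says nothing about cycles whose exponent
is close to or below $\chi_f$, and our proof gives no rate of growth
for the dimension.

\begin{question}
Let $V\subset\RR$ be a finite-dimensional $\QQ$-vector space. Can a
H\'enon map have infinitely many saddles with $\chi(p)\in V$?
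\end{question}

Section~\ref{section:large} depends on the stable and unstable
manifolds being curves.

\begin{question}
Does Theorem~\ref{theorem:main} hold for regular polynomial
automorphisms of $\CC^N$ when $N\ge3$?
\end{question}

\end{document}
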